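\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Co}{{\mathcal C}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\title[The uniqueness conjecture for almost all Markoff numbers]{Generalized Markoff Maps and the Uniqueness Conjecture for Almost All Markoff Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Building on the work of Bowditch and of Tan, Wong and Zhang, we study repeated values of generalized Markoff maps. We show that the uniqueness conjecture of Frobenius holds for almost all Markoff numbers. The number of Markoff triples with entries at most $x$ has order $(\log x)^2$, and only $O((\log x)^{1+\varepsilon})$ of them share their largest entry with another triple. Hence Zagier's asymptotic formula holds unconditionally for the number of distinct Markoff numbers. More generally, on any hyperbolic one-holed torus, all but $O(L^{1+\varepsilon})$ of the simple closed geodesics of length at most $L$ are determined up to isometry by their lengths.
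\end{abstract}

\maketitle

\section{{\bf Introduction}}

In \cite{zagier} Zagier counted the solutions in positive integers of Markoff's equation $a^2+b^2+c^2=3abc$. He showed that the number $M(x)$ of solutions with $a\le b\le c\le x$ satisfies
\begin{equation}\label{eq:zagier}
M(x)=C(\log x)^2+O\big(\log x\,(\log\log x)^2\big),\qquad C=0.1807\ldots.
\end{equation}
The entries $c$ are the Markoff numbers, and (\ref{eq:zagier}) counts them with multiplicity. The uniqueness conjecture, which goes back to Frobenius \cite{frobenius} in 1913, says that $c$ determines $a$ and $b$; see \cite{aigner} for its history. It has been proved when $c$, $3c-2$ or $3c+2$ is a prime power or a restricted multiple of one, by Baragar \cite{baragar}, Schmutz \cite{schmutz96}, Button \cite{button}, Zhang \cite{zhang} and others. These criteria are not known to cover a positive proportion of the Markoff numbers. Indeed Bourgain, Gamburd and Sarnak \cite{bgs} showed that almost all Markoff numbers are composite.

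There is also a geometric approach, in which the Markoff numbers record the lengths of the simple closed geodesics on the modular torus. McShane and Rivin \cite{mr} extended these lengths to a norm on homology, whose unit circle has a corner in each rational direction and is very flat in between. Schmutz \cite{schmutz98} conjectured that on any once-punctured torus at most six simple closed geodesics have the same length; see also \cite{mp}. Recently Doan, Li and Nguyen \cite{dln} used the flatness of the unit circle to show that at most $O((\log L)^2)$ of them have length $L$. With (\ref{eq:zagier}), this gives $\gg(\log x/\log\log x)^2$ distinct Markoff numbers up to $x$. As far as we know, it has remained open whether almost all Markoff numbers are unique, and even whether the number of distinct ones has order $(\log x)^2$.

This paper answers both questions affirmatively (Theorem \ref{thm:markoff}), with an exceptional set whose size is roughly the square root of the total. The full conjecture of Frobenius remains open. Our result is a special case of a theorem on generalized Markoff maps (Theorem \ref{thm:main}), which also gives the conjecture of Schmutz for almost all lengths on every torus (Corollary \ref{cor:torus}).

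We start from the method by which Bowditch \cite{bowditch} proved McShane's identity and Tan, Wong and Zhang \cite{twz} generalized it. One sums edge weights over larger and larger circular sets of edges in the Farey tree, and controls the error by Fibonacci growth. With a different weight, this expresses the length of a curve $v$ as a series $\sum m_X|X\wedge v|$ with exponentially decreasing coefficients. So the length is linear, up to a tiny error, on each of a small number of cones. We regard a pair of curves of equal length as a point of $\Z^4$. As in the determinant method of Jarn\'{\i}k and of Bombieri and Pila \cite{bp}, the points belonging to one pair of cones lie in a proper subspace. The main work is to bound the number of points in such a subspace. Roughly, if they were plentiful on both sides of a corner, then that corner would have to cancel against another one, and this can happen only rarely.

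In \S\ref{s:notation} we fix the notation and state the results. In \S\ref{s:norm} we prove the series expansion and draw some consequences. Subspaces of dimension two are treated in \S\ref{s:plane}, and the proofs are completed in \S\ref{s:proof}.

\section{{\bf Notation and statements of results}}\label{s:notation}

\hd{Generalized Markoff maps.} Let $\Omega$ be the set of primitive vectors of $\Z^2$ up to sign, and write $u\wedge v=\det(u,v)$. We call $X$ and $Y$ {\it neighbors} if $X\wedge Y=\pm1$. A {\it $\mu$-Markoff map} is a function $\phi$ on $\Omega$ such that, for all neighbors $X,Y$, the values $x=\phi(X)$, $y=\phi(Y)$, $z=\phi(X+Y)$ satisfy
\[
x^2+y^2+z^2-xyz=\mu,\qquad z+\phi(X-Y)=xy.
\]
The map is determined by any one such triple $(x,y,z)$.

We say that $\phi$ is {\it geometric} if $\mu<4$ and all values of $\phi$ are real and greater than $2$. The traces of the simple closed geodesics on a hyperbolic torus with one geodesic boundary component ($\mu<0$), one cusp ($\mu=0$) or one cone point of angle less than $2\pi$ ($0<\mu<4$) form such a map; see \cite{goldman,twz}. We put
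\[
\nm X=\cosh^{-1}(\phi(X)/2),
\]
which is half the length of the geodesic $X$.

\hd{Coincidences.} A {\it symmetry} of $\phi$ is a matrix $A\in{\rm GL}(2,\Z)$ with $\phi\circ A=\phi$. A {\it coincidence} is a pair $(v,w)$ of primitive vectors such that $\phi(v)=\phi(w)$ and no symmetry takes $v$ to $w$. Let $\Co(L)\subset\Z^4$ be the set of coincidences with $\nm v\le L$.

\begin{thm}\label{thm:main}
Let $\phi$ be a geometric $\mu$-Markoff map and let $\varepsilon>0$. Then
\[
\#\,\Co(L)=O(L^{1+\varepsilon}).
\]
\end{thm}

\begin{thm}\label{thm:markoff}
Let $\varepsilon>0$. The number of Markoff triples $a\le b\le c\le x$ for which $c$ is also the largest entry of a different Markoff triple is $O((\log x)^{1+\varepsilon})$. Consequently, the number of distinct Markoff numbers not exceeding $x$ is
\[
C(\log x)^2+O\big((\log x)^{1+\varepsilon}\big),
\]
where $C$ is the constant in {\rm(\ref{eq:zagier})}.
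\end{thm}

\begin{cor}\label{cor:torus}
Let $\mathbb T$ be a hyperbolic torus as above and let $\varepsilon>0$. For all but $O(L^{1+\varepsilon})$ of the simple closed geodesics $\gamma$ of length at most $L$, every simple closed geodesic of the same length is the image of $\gamma$ under an isometry of $\mathbb T$. In particular, the length of such a $\gamma$ has multiplicity at most six.
\end{cor}

\noindent{\it Remarks.}
\begin{itemize}
\item[(i)] The total number of simple closed geodesics of length at most $L$ has order $L^2$.
\item[(ii)] The exponent $1$ comes from orbits of Dehn twists, such as the one giving the Markoff numbers $1,2,5,13,34,\ldots$. Such an orbit can have $\gg L$ members of length at most $L$, and our estimates do not rule out that all of them are exceptional.
\end{itemize}

\hd{Some conventions.} From now on $\phi$ is a fixed geometric map and $L$ is large. Implied constants may depend on $\phi$ and $\varepsilon$, and $|v|$ is the Euclidean length of $v$. We set
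\[
Q=(\log L)^2,
\]
and we absorb powers of $Q$ into $L^\varepsilon$ without comment. We write $a\prec b$ if $|a|\le L^{O(1)}b$, and call $a$ {\it negligible} if $a\prec e^{-Q}$. A nonzero rational number with denominator $\prec1$ is never negligible.

\section{{\bf The length norm of a generalized Markoff map}}\label{s:norm}

\hd{Fibonacci growth.} Since $\phi>2$, the map $\phi$ satisfies Bowditch's Q-conditions. We use two results from \cite[\S3]{twz}, which for $\mu=0$ are due to Bowditch \cite{bowditch}. The first is that $\log\phi$ has Fibonacci growth, which here means that
\begin{equation}\label{eq:fib}
\log\phi(X)\asymp\nm X\asymp|X|\qquad(X\in\Omega).
\end{equation}
In particular $\phi$ is bounded away from $2$. The second is that the Farey tree has a sink, toward which every edge points. We state it in terms of cones.

\hd{Farey cones.} For neighbors $X,Y$, let $[X,Y]$ be the closed cone that they span. We call $X,Y$ its {\it edges}, $X+Y$ its {\it mediant}, and $[X,X+Y]$, $[X+Y,Y]$ its {\it children}. The three mutual neighbors at the sink, taken with both signs, divide $\R^2$ into six cones. These and their descendants are the {\it Farey cones}. The second result says that
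\begin{equation}\label{eq:arrow}
\phi(X+Y)\ge\phi(X-Y)\quad\text{for every Farey cone }[X,Y].
\end{equation}
Within a Farey cone we write $u<v$ if $u\wedge v>0$, and $(u,v)$ for the open cone between $u$ and $v$. Sums over a cone are over its primitive vectors.

\hd{The edge weight $\psi$.} For $X\in\Omega$ with $x=\phi(X)$, put
\[
m_X=\frac12\log\frac{x^2-\mu}{x^2-4}=\frac12\log\Big(1+\frac{4-\mu}{4\sinh^2\nm X}\Big)>0.
\]
Then
\begin{equation}\label{eq:m}
m_X=\tfrac12(4-\mu)\,e^{-2\nm X}\big(1+O(e^{-2\nm X})\big),\qquad m_X\asymp e^{-2\nm X}.
\end{equation}
If $Y$ is a neighbor of $X$, the two defining relations give
\[
\phi(Y+nX)=\alpha e^{n\nm X}+\beta e^{-n\nm X},\qquad \alpha,\beta>0,\quad\alpha\beta=e^{2m_X}.
\]
We define $\psi(X,Y)=\nm Y-\log\alpha$.

The next formula is closely related to the known computations of the corners of the McShane--Rivin norm for $\mu=0$; see \cite{mr,sv,hines,gaster}. We include a proof for all $\mu<4$.

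\begin{prop}\label{prop:series}
For every primitive vector $v$,
\begin{equation}\label{eq:series}
\nm v=\sum_{X\in\Omega}m_X\,|X\wedge v|.
\end{equation}
\end{prop}

\begin{proof}
Let $[X,Y]$ be a Farey cone, with its edges in either order, and let $y=\phi(Y)$. By (\ref{eq:arrow}) we have $\alpha\ge\beta$. Hence $2\alpha=y+\sqrt{y^2-4\alpha\beta}$, while $2e^{\nm Y}=y+\sqrt{y^2-4}$. It follows that
\begin{equation}\label{eq:psi}
0\le\psi(X,Y)\ll(\alpha\beta-1)\,y^{-2}\ll(xy)^{-2}\le\phi(X+Y)^{-2}.
\end{equation}

Consider the fan formed by the Farey cones of the $k$th generation. Let $N_k$ be the even function that is linear on each of these cones and equals $\nm X$ at each edge $X$. If $X^-,X,X^+$ are consecutive edges, then $X^++X^-=jX$ for an integer $j$. Put $2c_X=\nm{X^+}+\nm{X^-}-j\nm X$. The function $N_k(v)-\sum c_X|X\wedge v|$, where the sum is over the edges up to sign, has no corners. So it is linear, and being even it is zero.

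Replacing $Y$ by $-Y$ interchanges $\alpha$ and $\beta$, and replacing $Y$ by $Y+jX$ multiplies $\alpha$ by $e^{j\nm X}$. Therefore
\[
2c_X=2m_X+\psi(X,X^+)+\psi(X,X^-).
\]
By (\ref{eq:psi}), the weights $\psi$ contribute $O\big(|v|\sum|Z|\,\phi(Z)^{-2}\big)$ to $N_k(v)$, where $Z$ runs over the mediants of the fan. This tends to $0$ as $k\to\infty$, by (\ref{eq:fib}). Since $N_k(v)=\nm v$ for large $k$, the formula follows.
\end{proof}

We use (\ref{eq:series}) to define $\nm v$ for all $v\in\R^2$. This is a norm, and it is strictly convex because the rational directions are dense.

\hd{Admissible cones.} For a cone $I$, let $n(I)$ be the least norm of a primitive vector in its interior. For a Farey cone $\tau=[X,Y]$, let $r(\tau)=\min\{\nm X,\nm Y\}$. We call $\tau$ {\it admissible} if $n(\tau)>3Q$ and its edges have norm at most $5L$. We call it {\it long} if in addition $r(\tau)\ge Q$.

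By (\ref{eq:fib}) and (\ref{eq:m}), for $R=O(L)$ we have
\begin{equation}\label{eq:tail}
\sum_{\nm X\ge R}m_X|X|^2\prec e^{-2R}.
\end{equation}
The terms of (\ref{eq:series}) for which $\pm X$ is not interior to $\tau$ add up, on $\tau$, to a linear form $\lambda_\tau$. If $R\le n(\tau)$ and $R=O(L)$, then
\begin{equation}\label{eq:linear}
\nm v-\lambda_\tau(v)\prec e^{-2R}\qquad(v\in\tau,\ |v|\prec1).
\end{equation}
Thus on an admissible cone the norm is additive on vectors of size $\prec1$, up to a negligible error. In particular the mediant is the shortest interior primitive vector, it is longer than both edges, and $r$ does not decrease on passing to a child.

\begin{lem}\label{lem:gap}
Let $\tau$ be a long cone and $I\subset\tau$ an open cone with $n(I)\le2L$. Let $X$ be a shortest primitive vector in $I$.
\begin{enumerate}
\item Every other primitive vector in $I$ has norm at least $\nm X+r(\tau)-1$.
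\item Suppose that $I$ lies in a child of $\tau$ and contains two primitive vectors of norm at most $2L$. Then the second shortest primitive vector $U$ in $I$ is a neighbor of $X$, and every primitive vector in $I$ other than $X$ and $U$ has norm at least $\nm U+r(\tau)-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Only vectors of norm at most $5L$ matter, so we may use additivity. Let $[X_0,Y_0]\subset\tau$ be the smallest Farey cone containing $I$. Its mediant lies in $I$, and its other interior primitive vectors are $aX_0+bY_0$ with $a,b\ge1$ and $a+b\ge3$. Hence $X=X_0+Y_0$, and (1) follows.

The ray through $X$ cuts $I$ into two open cones. By the same argument, their shortest primitive vectors have the form $X_0+kX$ and $Y_0+k'X$ with $k,k'\ge1$, and each is shorter by at least $r(\tau)-1$ than all others on its side. Both are neighbors of $X$. Up to a negligible error, their norms differ by
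\[
\nm{X_0}-\nm{Y_0}+(k-k')\big(\nm{X_0}+\nm{Y_0}\big).
\]
If $k\ne k'$, this has absolute value at least $2r(\tau)$. If $k=k'$, we use that the parent of $[X_0,Y_0]$ lies in $\tau$. Say its edges are $Y_0$ and $X_0-Y_0$. Then $\nm{X_0}-\nm{Y_0}$ equals $\nm{X_0-Y_0}\ge r(\tau)$ up to a negligible error. This proves (2).
\end{proof}

\hd{Two interpolation identities.} These will convert zeros of a series like (\ref{eq:series}) into relations among its coefficients.

\begin{lem}\label{lem:interp}
Let $F(v)=\sum_{X\in\Omega}c_X|X\wedge v|$, where $\sum|c_X||X|<\infty$, and let $v_1<v_2<\cdots$ be integer vectors in a Farey cone.
\begin{enumerate}
\item We have
\[
(v_2\wedge v_3)F(v_1)-(v_1\wedge v_3)F(v_2)+(v_1\wedge v_2)F(v_3)=\sum_{v_1<X<v_3}t_Xc_X,
\]
where the $t_X$ are positive integers with $t_X\ll|v_1||v_2||v_3||X|$.
\item If $F$ vanishes at $v_1,v_2,v_3,v_4$, then $\sum_{v_1<X<v_4}c_X\widehat X=0$, where
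\[
\widehat X=\frac{v_1\wedge X}{v_1\wedge v_2}\,v_2,\qquad\widehat X=X,\qquad\widehat X=\frac{X\wedge v_4}{v_3\wedge v_4}\,v_3
\]
for $X<v_2$, for $v_2\le X\le v_3$ and for $X>v_3$, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to examine a single function $G(v)=|X\wedge v|$. The left side of (1) vanishes on linear functions. For $G$ it is therefore $0$ unless $\pm X\in(v_1,v_3)$. It equals $2(v_2\wedge v_3)(v_1\wedge X)$ if $v_1<X\le v_2$, and $2(v_1\wedge v_2)(X\wedge v_3)$ if $v_2\le X<v_3$.

For (2), take the linear form that agrees with $G$ at $v_3,v_4$ and subtract the one that agrees with $G$ at $v_1,v_2$. The difference is $v\mapsto2\widehat X\wedge v$ if $X\in(v_1,v_4)$, and is $0$ if $\pm X\notin(v_1,v_4)$. For $F$ both linear forms are zero.
\end{proof}

\section{{\bf Coincidences in a plane}}\label{s:plane}

The {\it rank} of a set of coincidences is the dimension of its span in $\R^4$. This section proves the following estimate.

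\begin{prop}\label{prop:plane}
Let $\tau,\tau'$ be admissible cones, and let $P\subset\Co(L)\cap(\tau\times\tau')$ have rank at most $2$. Then $\#P\ll L^{1+\varepsilon}/r(\tau)$.
\end{prop}

\hd{The matrix $A$ and the function $F$.} Suppose that all pairs in $P$ have the same $v$. Then their vectors $w$ are collinear and have equal norms, so $\#P\le2$ by strict convexity. The same holds if they all have the same $w$. In the remaining case, the span of $P$ is the graph of a matrix $A\in{\rm GL}(2,{\mathbf Q})$. By Cramer's rule $A=B/d$, where the integer $d$ and the entries of the integer matrix $B$ are $\prec1$. Put $\delta=|\det A|$.

For primitive $X$ write
\[
AX=g_XX',\qquad g_X>0,\quad X'\text{ primitive}.
\]
The integer $|d|g_X$ divides $\det B$. So $g_X$ has numerator and denominator $\prec1$, and by the divisor bound it takes only $O(L^\varepsilon)$ values. Also $|X|\prec|X'|\prec|X|$. Since $|X'\wedge Av|=\delta g_X^{-1}|X\wedge v|$, Proposition \ref{prop:series} gives
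\[
F(v):=\nm v-\nm{Av}=\sum_{X\in\Omega}c_X|X\wedge v|,\qquad c_X=m_X-\delta g_X^{-1}m_{X'}.
\]
By a {\it zero} we mean a vector $v$ with $(v,Av)\in P$. Every zero has $F(v)=0$ and $g_v=1$.

Let $I$ be the open cone between two zeros. Then $I\subset\tau$, $AI\subset\tau'$, and $n(I),n(AI)\le2L$. Applying Lemma \ref{lem:interp}(1) with $v_2=X$, we get
\begin{equation}\label{eq:Fsmall}
F(X)\prec|X|\sum_{Y\in I}|c_Y||Y|\qquad(X\in I\text{ primitive}).
\end{equation}
By (\ref{eq:tail}), the sum on the right is negligible.

If $I$ contains a third zero, the same lemma gives
\[
\sum_{X\in I}t_Xm_X=\sum_{X\in I}t_X\delta g_X^{-1}m_{X'}.
\]
All terms are positive. By (\ref{eq:m}) and (\ref{eq:tail}), the two sides are within factors $L^{O(1)}$ of $e^{-2n(I)}$ and $e^{-2n(AI)}$. Hence in this case
\begin{equation}\label{eq:tie}
|n(I)-n(AI)|\le Q.
\end{equation}

\hd{Cancellation of two corners.} The next lemma describes what happens when a dominant corner has two zeros on each side.

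\begin{lem}\label{lem:cancel}
Let $v_1<v_2<v_3<v_4$ be zeros. Let $X\in(v_2,v_3)$ and $U\in(v_1,v_4)$ be primitive, with $\nm X,\nm{U'}\le2L$, and put $M=\max\{m_X,m_{U'}\}$. Suppose that
\begin{equation}\label{eq:two}
m_XX-\delta g_U^{-1}m_{U'}\widehat U\prec Me^{-Q}.
\end{equation}
Then $U=X$, and
\begin{equation}\label{eq:special}
2\nm X\,(g_X^{-1}-1)-\log(\delta g_X^{-1})\quad\text{is negligible.}
\end{equation}
\end{lem}

\begin{proof}
The vector $\widehat U$ is parallel to $v_2$, to $U$ or to $v_3$. So if $U\ne X$, then $X\wedge\widehat U$ is a nonzero rational number with denominator $\prec1$. Taking the wedge product of (\ref{eq:two}) with $X$ and with $\widehat U$ then gives $M\prec Me^{-Q}$, which is absurd.

Hence $U=X$, and (\ref{eq:two}) shows that $\log(m_X/m_{X'})-\log(\delta g_X^{-1})$ is negligible. By (\ref{eq:m}), so is $\log(m_X/m_{X'})-2(\nm{X'}-\nm X)$. By (\ref{eq:Fsmall}), so is $\nm X-g_X\nm{X'}=F(X)$. Together these give (\ref{eq:special}).
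\end{proof}

\begin{lem}\label{lem:det}
Proposition \ref{prop:plane} holds if $\tau$ and $\tau'$ are long and $\delta\ne1$.
\end{lem}

\begin{proof}
Call a Farey cone in $\tau$ {\it heavy} if its interior contains at least two zeros. The heavy cones form a finite tree $T$. Apart from at most three exceptions, every zero is either the mediant of a heavy cone, or the only interior zero of a child of a heavy cone. So $\#P\le3\,\#T+3$. Let $S$ be the set of mediants of those cones which have two heavy children.

\medskip
{\bf Claim.} $\sum_{X\in S}1/\nm X\ll L^\varepsilon/r(\tau)$.

\medskip
Let $X\in S$, and choose zeros $v_1<v_2<X<v_3<v_4$ in the interiors of the two children. Then $X$ is the shortest primitive vector in $I=(v_1,v_4)$. Let $U\in I$ be such that $U'$ is the shortest primitive vector in $AI$. Apply Lemma \ref{lem:gap}(1) to $I$ and to $AI$, and use (\ref{eq:tail}). We find that in the relation of Lemma \ref{lem:interp}(2), the terms other than the two displayed in (\ref{eq:two}) contribute $\prec Me^{-Q}$. So (\ref{eq:two}) holds, and hence so does (\ref{eq:special}).

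As $\delta\ne1$, the number $\log\delta$ is not negligible, and therefore $g_X\ne1$. Now (\ref{eq:special}) shows that $\nm X$ differs by a negligible amount from a number $R$ that depends only on $g_X$. Write $\tau=[X_0,Y_0]$ and $X=aX_0+bY_0$. Given $R$, there are $O(R/r(\tau))$ choices for $a$, and each leaves at most one choice for $b$. So each value of $g_X$ contributes $O(1/r(\tau))$ to the sum. There are $O(L^\varepsilon)$ values, which proves the claim.

Now divide $T$ into descending paths. At a cone with two heavy children and mediant $X$, continue the path into the child containing the shorter edge. Start a new path at the other child $\tau_1$, which has $r(\tau_1)\gg\nm X$. Along a path starting at a cone $\tau_1$, the norm of the mediant is at most $L$ and increases by at least $r(\tau_1)-1$ at each step. So the path has $O(L/r(\tau_1))$ cones, and
\[
\#T\ll\frac L{r(\tau)}+\sum_{X\in S}\frac L{\nm X}\ll\frac{L^{1+\varepsilon}}{r(\tau)}.\qedhere
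\]
\end{proof}

\begin{lem}\label{lem:unimod}
Proposition \ref{prop:plane} holds if $\tau$ and $\tau'$ are long and $\delta=1$.
\end{lem}

\begin{proof}
After dividing $P$ into four parts, we may assume that it lies in the product of a child of $\tau$ and a child of $\tau'$. Call a primitive vector $X$ {\it inert} if $g_X=1$. We first show that inert vectors can be ignored.

Let $I$ be the open cone between two zeros. Let $C_0$ and $C_1$ be the sums of $|c_X||X|$ over the inert and the non-inert $X\in I$, respectively. The number $m_X$ is a function of $t=\nm X$ whose derivative is $O(e^{-2t})$. So for inert $X$,
\[
|c_X|=|m_X-m_{X'}|\ll(m_X+m_{X'})\,|F(X)|.
\]
By (\ref{eq:Fsmall}) and (\ref{eq:tail}) we get $C_0\prec e^{-Q}(C_0+C_1)$, and hence
\begin{equation}\label{eq:inert}
C_0\prec e^{-Q}C_1.
\end{equation}

Suppose that $A\in{\rm GL}(2,\Z)$. Then every primitive vector is inert, so $C_1=0$ and $C_0=0$. By (\ref{eq:Fsmall}), the $\mu$-Markoff maps $\phi$ and $\phi\circ A$ agree on $I$. As $I$ contains three mutual neighbors, $A$ is a symmetry. This contradicts the definition of a coincidence, so there is at most one zero.

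Now suppose that $A\notin{\rm GL}(2,\Z)$. Since $\delta=1$, two inert vectors $X,Y$ cannot be neighbors, and neither can their images $X',Y'$. Let $z_1<\cdots<z_k$ be zeros, with $k\ge4$, and put $I=(z_1,z_k)$. Let $X$ be the shortest non-inert vector in $I$. It is the shortest or the second shortest primitive vector in $I$, and $\nm X\le2L$. By Lemma \ref{lem:gap}, every other non-inert vector in $I$ has norm at least $\nm X+r(\tau)-1$. In the same way there is a non-inert $U\in I$, with $\nm{U'}\le2L$, such that $\nm{Y'}\ge\nm{U'}+Q-1$ for all other non-inert $Y\in I$.

\medskip
{\bf Claim.} Either $X<z_2$ or $X>z_{k-1}$.

\medskip
Zeros are inert, so otherwise $z_2<X<z_{k-1}$. Apply Lemma \ref{lem:interp}(2) to $z_1,z_2,z_{k-1},z_k$, and let $M=\max\{m_X,m_{U'}\}$. By (\ref{eq:tail}) we have $C_1\prec M$, so by (\ref{eq:inert}) the inert vectors contribute $\prec Me^{-Q}$. The non-inert terms other than the two in (\ref{eq:two}) also contribute $\prec Me^{-Q}$. Lemma \ref{lem:cancel} now shows that
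\[
2\nm X\,(t-1)-\log t
\]
is negligible, where $t=g_X^{-1}\ne1$. If $t\ge1/2$, this has absolute value at least $|t-1|$, which is not negligible. If $t<1/2$, its absolute value is at least $3Q-O(\log L)$. This contradiction proves the claim.

By the claim, we can delete $z_1$ or $z_k$ so that $X$ no longer lies between the extreme zeros. If at least four zeros remain, the norm of the shortest non-inert vector between the extreme ones has increased by at least $r(\tau)-1$. This norm never exceeds $2L$. Repeating the step gives $k\ll L/r(\tau)$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:plane}.}
The case where both cones are long is settled. We may also interchange $\tau$ and $\tau'$ in it, so that in this case
\begin{equation}\label{eq:both}
\#P\ll L^{1+\varepsilon}/\max\{r(\tau),r(\tau')\}.
\end{equation}

An admissible cone that is not long has the form $[X,Y]$ with $\nm Y<Q\le\nm X$. Put $X_j=X+jY$ and $R_j=\nm{X_j}$ for $j\ge0$. Apart from the ray through $Y$, the cone is the union of the cones $[X_j,X_{j+1}]$. Only those with $R_j\le L$ contain primitive vectors of norm at most $L$. These cones are long, and they have $r=R_j$ and $1\ll R_{j+1}-R_j\le Q$.

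Suppose that $\tau$ is long and that $\tau'=[X,Y]$ is not. Discard the zero $z$ with $Az=Y$, if there is one. Assign every other zero $z$ to the index $j$ for which $Az\in[X_j,X_{j+1}]$ and $Az\ne X_{j+1}$. Let $J$ be the set of indices that occur, choose a zero $z_j$ for each $j\in J$, and let $k=\max J$.

For $j\in J$ other than the two largest indices, let $I_j$ be the open cone between $z_j$ and $z_k$. It contains a third zero. The cone $AI_j$ lies in $[X_j,Y]$ and contains its mediant, so $n(AI_j)=R_{j+1}$. By (\ref{eq:tie}),
\[
|n(I_j)-R_{j+1}|\le Q.
\]
The cones $I_j$ are nested, so by Lemma \ref{lem:gap}(1) distinct values of $n(I_j)$ differ by at least $r(\tau)-1$. Therefore
\[
\#\{j\in J: R_j\le R\}\ll Q\,\big(1+R/r(\tau)\big)\qquad\text{for all }R>0.
\]
By (\ref{eq:both}), the index $j$ accounts for $O(L^{1+\varepsilon}/\max\{r(\tau),R_j\})$ zeros. Summing over dyadic ranges of $R_j$ gives $\#P\ll L^{1+\varepsilon}/r(\tau)$.

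Finally, suppose that $\tau=[X,Y]$ is not long. Applying what we have proved to each cone $[X_j,X_{j+1}]$ gives
\[
\#P\ll1+L^{1+\varepsilon}\sum_{R_j\le L}1/R_j\ll L^{1+\varepsilon}\log L.
\]
This is enough, because $r(\tau)<Q$. \qed

\section{{\bf Proofs of Theorems \ref{thm:main} and \ref{thm:markoff}}}\label{s:proof}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
Subdivide the six initial cones until no cone has an interior primitive vector of norm at most $3Q$. Every cone that gets subdivided has a mediant of size $O(Q)$. So we obtain $O(Q^2)$ admissible cones covering $\R^2$. Write
\[
\Co(\tau,\tau')=\Co(L)\cap(\tau\times\tau').
\]
It suffices to prove that $\#\Co(\sigma,\sigma')\ll L^{1+\varepsilon}$ for any two of these cones $\sigma,\sigma'$.

Let $\tau\subset\sigma$ and $\tau'\subset\sigma'$ be admissible, and let $R\le\min\{n(\tau),n(\tau')\}$. By (\ref{eq:linear}),
\begin{equation}\label{eq:form}
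\lambda_\tau(v)-\lambda_{\tau'}(w)\prec e^{-2R}
\end{equation}
for all $(v,w)\in\Co(\tau,\tau')$. By Cramer's rule, (\ref{eq:form}) then holds for every integer vector $(v,w)$ of size $\prec1$ in the span of $\Co(\tau,\tau')$.

Let $V$ be the span of $\Co(\sigma,\sigma')$. If $(u,0)\in V$ is a nonzero integer vector of size $\prec1$, then $\lambda_\sigma(u)$ is negligible, and so $\pm u\notin\sigma$ by (\ref{eq:linear}). In particular $V\ne\R^4$. If $\dim V\le2$, we are done by Proposition \ref{prop:plane}. So assume that $\dim V=3$. Then $V$ does contain such a vector $(u,0)$, and we fix one. The numbers $Z\wedge u$, for primitive $Z\in\sigma$, are nonzero integers which all have the same sign.

\medskip
{\bf Claim.} Let $\tau\subset\sigma$ and $\tau'\subset\sigma'$ be admissible, with $n(\tau)\le n(\tau')$ and $n(\tau)\le L$. Then $\tau$ has a child $\tau_*$ such that $\Co(\tau_*,\tau')$ is a union of $O(Q^2)$ sets of rank at most $2$.

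\medskip
Let $X$ be the mediant of $\tau$ and put $R=\nm X$. Subdivide $\tau$ and $\tau'$ until no cone has an interior primitive vector of norm at most $R+Q$. Each of $\tau,\tau'$ has an edge of norm at least $Q$ and a mediant of norm at least $R$. By additivity, each is therefore cut into $O(Q)$ pieces.

If the claim fails, there are pieces $\tau_1,\tau_2$ of $\tau$ on opposite sides of $X$, and pieces $\tau_1',\tau_2'$ of $\tau'$, such that both sets $\Co(\tau_i,\tau_i')$ have rank $3$. Both sets then span $V$, and (\ref{eq:form}) gives
\[
\lambda_{\tau_1}(u),\ \lambda_{\tau_2}(u)\prec e^{-2R-2Q}.
\]
On the other hand, the definition of $\lambda_{\tau_i}$ gives
\[
\lambda_{\tau_2}(u)-\lambda_{\tau_1}(u)=\pm\sum_Z k_Z\,m_Z\,(Z\wedge u).
\]
Here $k_Z=1$ if $Z$ is interior to $\tau_1$ or $\tau_2$, $k_Z=2$ if $Z$ lies between these interiors, and $k_Z=0$ otherwise. All terms have the same sign, and $k_X=2$. So the difference has absolute value at least $2m_X\gg e^{-2R}$. This contradiction proves the claim. By symmetry, the claim also holds with the two factors interchanged.

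Start with $(\tau,\tau')=(\sigma,\sigma')$. At each step apply the claim to the cone with the smaller value of $n$, set aside the coincidences belonging to the child $\tau_*$, and continue with the other child. We stop when both cones have $n>L$. At that point $v$ and $w$ must be edges, so at most four coincidences remain. By Proposition \ref{prop:plane}, each step sets aside $O(Q^2L^{1+\varepsilon}/r(\tau_*))$ coincidences.

Consider the steps taken in one of the two factors. The shorter edge of $\tau_*$ is the edge of the current cone that is dropped at that step. No edge is dropped twice, and each dropped edge is either one of the two initial edges or an earlier mediant. The norms of successive mediants are at most $L$, and they increase by at least a positive constant. Hence $\sum1/r(\tau_*)\ll\log L$. It follows that $\#\Co(\sigma,\sigma')\ll Q^2L^{1+\varepsilon}\log L$, which proves the theorem. \qed

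\medskip
\noindent{\bf Proof of Theorem \ref{thm:markoff}.}
Let $\phi$ be the $0$-Markoff map that takes the values $3,3,3$ on three mutual neighbors. By Markoff's classical description of the solutions \cite{aigner}, the values of $\phi/3$ on triples of mutual neighbors are exactly the Markoff triples. In particular $\phi$ is geometric.

For each Markoff triple $a\le b\le c$ with $c>2$, choose three mutual neighbors with these values, and let $X$ be the one with value $c$. We have $b<c$. The values of $\phi/3$ on the neighbors of $X$ form a sequence with $y_{n+1}+y_{n-1}=3cy_n$, $y_0=a$ and $y_1=b$. Thus $y_{-1},y_2>c$, and the sequence increases from there in both directions. So $a$ and $b$ are the only terms smaller than $c$. The triple can therefore be recovered from $X$, or from the image of $X$ under any symmetry.

It follows that two different triples with the same largest entry $c\le x$ give a coincidence in $\Co(\log3x)$, whose first coordinate determines the first triple. Theorem \ref{thm:main} now gives the first assertion. The second follows from it and (\ref{eq:zagier}). \qed

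\medskip
\noindent{\bf Proof of Corollary \ref{cor:torus}.}
A marked hyperbolic structure on the torus is determined by its Markoff map, so every symmetry of the map is induced by an isometry. The first assertion thus follows from Theorem \ref{thm:main}. The symmetries preserve a norm, so they form a finite group. Its image in ${\rm PGL}(2,\Z)$ has order at most six, which gives the second assertion. \qed

\end{document}
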